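\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tv}{\mathrm{tv}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
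\newcommand{\cQ}{\mathcal Q}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title{Absence of cutoff for the critical planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At high temperature the stochastic Ising model has cutoff, and its mixing time exceeds its relaxation time by a logarithmic factor. At the critical point of the square lattice, dynamic scaling suggests that these two times should instead have the same order. Both are known to be polynomial in the side-length, but their exponents are unknown, and the general comparison between them loses a factor of the volume.

We show that for the critical Ising model on the two-dimensional torus, or on a square with plus boundary conditions, the worst-case total-variation distance at time $t$ is within an absolute constant factor of $e^{-t/\trel}$. In particular there is no cutoff. The mixing time, the $L^\infty$ mixing time and the inverse log-Sobolev constant are all of order $\trel$.

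We also show that periodic and plus boundary conditions give relaxation times of the same order, and that no boundary condition is faster by more than a constant factor.
\end{abstract}

\maketitle

\section{Introduction}

Above the critical temperature, the Glauber dynamics for the Ising model reaches equilibrium abruptly: its total-variation distance falls from nearly $1$ to nearly $0$ over a negligible fraction of the mixing time. This \emph{cutoff} was established for the complete graph by Levin, Luczak and Peres~\cite{LLP}. Lubetzky and Sly proved it on lattices throughout the high temperature phase~\cite{LS13,LS16}, and on every graph of maximum degree $d$ when the inverse-temperature $\beta$ is a small multiple of $1/d$~\cite{LS17}. Recent work extends the phenomenon to the Potts model~\cite{SY} and derives it from Poincar\'e inequalities out of equilibrium~\cite{PS}.

These results are instances of a principle of Peres, which predicts cutoff whenever the mixing time $\tmix$ is much larger than the relaxation time $\trel$, the inverse of the spectral gap. The condition is necessary for reversible chains (see~\cite{LP}). At high temperature it holds because the system consists of many nearly independent parts, which makes $\tmix/\trel$ logarithmic in the volume. At the critical point this picture breaks down, and the question is whether cutoff goes with it. On the complete graph, Ding, Lubetzky and Peres~\cite{DLP1} showed that it does: $\tmix\asymp\trel$ in the critical window. Their proof reduces the dynamics to a birth-and-death chain.

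For the square lattice at $\beta_c$, the basic theorem is due to Lubetzky and Sly~\cite{LS12}: on a box of side $n$ one has $cn^{7/4}\le\trel\le n^C$ under any boundary condition. The lower bound follows an argument of Holley, and the exponent $7/4$ has since been raised to $2$~\cite{MSW}. Simulations suggest that the true exponent is about $2.17$. Thus $\tmix$ and $\trel$ cannot be compared by estimating each separately, and the general inequality between them, $\tmix\le Cn^2\trel$ in this case, does not even show that they have the same exponent. Sharper tools have been developed in high dimensions~\cite{BD} and on trees~\cite{DLP2}, but they do not apply in the plane.

There are two obstacles to a direct comparison. First, monotonicity controls the expectations of increasing observables, but it does not bound the total-variation distance from a general state by that from the all-plus state. Second, a recursion over scales produces boxes with arbitrary frozen boundaries, and these are not known to relax as fast as the original system.

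In this paper we overcome both obstacles, and show that $\tmix\asymp\trel$ at the critical point of $\Z^2$ without identifying the order of either.

\subsection{Results}
Throughout, $\beta=\beta_c=\frac12\log(1+\sqrt2)$. We write $P_t$ for the heat-bath Glauber dynamics in which each site is updated at rate one, $\pi$ for its stationary measure, and
\[ d_\tv(t)=\max_x\|P_t(x,\cdot)-\pi\|_\tv\,.\]

\begin{maintheorem}\label{thm-main}
There is an absolute constant $C$ such that the following holds for the critical Ising model on the torus $(\Z/n\Z)^2$, and on the square $\{1,\ldots,n\}^2$ with plus (or minus) boundary conditions. For all $n\ge3$ and $t\ge0$,
\begin{equation}\label{eq-main}
\tfrac12\, e^{-t/\trel}\le d_\tv(t)\le C e^{-t/\trel}\,.
\end{equation}
Hence $\tmix(\epsilon)=\big(\log\frac1\epsilon+O(1)\big)\trel$ uniformly in $n$ and $\epsilon$, and there is no cutoff along any sequence of side-lengths. Moreover,
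\begin{equation}\label{eq-ultra}
\max_{x,y}\frac{P_t(x,y)}{\pi(y)}\le\exp\Big[C\,(\trel/t)^{8/7}\Big]\qquad\mbox{for }0<t\le 2\trel\,,
\end{equation}
and the log-Sobolev inequality $\Ent_\pi(f^2)\le C\trel\,\cE(f)$ holds, where $\cE$ is the Dirichlet form.
\end{maintheorem}

The bound~\eqref{eq-ultra} says that, from any of the $2^{n^2}$ configurations, the law of the dynamics has a bounded density after a fixed fraction of the relaxation time. Taking a trace, it also shows that for $s\ge1$ at most $\exp(Cs^{8/15})$ eigenvalues lie below $s$ times the gap, however large $n$ is. The theorem holds equally for Metropolis and other Glauber rates (Remark~\ref{rem-rates}).

Our second result, which is the main step toward the first, compares boundary conditions and scales. Let $\trel^\xi(n)$ be the relaxation time on the square of side $n$ with boundary condition $\xi$. Here $\xi$ may be periodic, free, or any fixed assignment of spins.

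\begin{maintheorem}\label{thm-bc}
There are absolute constants $c,C>0$ such that, for all $n\ge3$ and $1\le m\le n$:
\begin{enumerate}
\item (Periodic vs.\ plus) $\;c\,\trel^+(n)\le\trel^{\mathrm{per}}(n)\le C\,\trel^+(n)$.
\item (Plus is fastest) $\;\trel^\xi(n)\ge c\,(n/m)^{7/4}\,\trel^+(m)$ for every boundary condition $\xi$.
\end{enumerate}
\end{maintheorem}

We do not prove Theorem~\ref{thm-main} for free or mixed boundary conditions, and we do not treat temperatures that approach $\beta_c$ as $n$ grows.

The proofs are organized around one quantity: the largest relaxation time $\tau(r)$ of a simply connected region of size $r$ with plus boundary conditions. Every box finds itself inside a plus circuit for a positive fraction of the time, so the dynamics can imitate the resampling of an $r$-box in time $O(\tau(r))$. This removes arbitrary boundaries from the recursion. Next, crossing estimates show that entropy factorizes over $r$-boxes up to an additive error of $O(1)$ per box. Together these give a family of defective log-Sobolev inequalities, one for each scale. They imply~\eqref{eq-ultra}, provided that $\tau(r)\le C(r/n)^{7/4}\trel$.

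To prove that last inequality we transplant the slowest mode of a plus region into the torus. An increasing function that is nearly invariant under plus boundary conditions has a small Dirichlet form in \emph{every} environment, since any other boundary only pushes it down. The difficulty is that the plus measure is singular with respect to the bulk measure near its boundary, which may be an arbitrary fractal with thin slits, so the transplanted function could be almost constant. We rule this out by showing that the slow mode is macroscopic, and that it survives a slight thickening of the boundary.

Several tools are borrowed. The combination of block dynamics with crossing estimates originates in~\cite{LS12}. Our entropy factorization is a variant, with additive rather than multiplicative error, of those of Cesi~\cite{Cesi} and Caputo and Parisi~\cite{CP}. Updating a block only when a favorable event occurs beside it is a device from kinetically constrained models~\cite{CMRT}. The couplings in~\S\ref{sec-onesided} are a form of disagreement percolation~\cite{vdB}, and the passage to~\eqref{eq-ultra} is the method of Gross and of Davies and Simon~\cite{DS}.

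\subsection*{Organization}
Section~\ref{sec-framework} collects the equilibrium inputs, introduces block sweeps and states two propositions on $\tau(r)$. Section~\ref{sec-mixing} deduces Theorem~\ref{thm-main} from them. The first proposition is proved in~\S\ref{sec-circuits}. The second, along with Theorem~\ref{thm-bc}, is proved in~\S\ref{sec-bc}.

\section{Block sweeps for the critical Ising model}\label{sec-framework}

\subsection{Preliminaries}
The letters $c,C$ denote positive absolute constants that may change between appearances. Let $\Lambda_r=[-r,r]^2\cap\Z^2$. Distances and diameters are in the sup-norm unless stated otherwise, and $\cN_s(Z)$ is the set of sites within distance $s$ of $Z$. Paths and circuits use nearest-neighbor steps. A \emph{domain} is a finite subset of $\Z^2$ whose complement is connected.

\subsubsection*{Glauber dynamics and mixing}
The Ising measure $\pi$ on a finite set of sites $V$ gives $\sigma\in\{\pm1\}^V$ a weight proportional to $\exp(\beta\sum\sigma_u\sigma_v)$. The sum is over edges, including those that lead to frozen boundary spins. For a finite $D\subset\Z^2$, let $\mu_D^\pm$ be the measure in which all spins outside $D$ are frozen to $\pm1$. We call $(V,\pi)$ a \emph{standard model} if $V$ is a torus, or if $V$ is a domain and $\pi=\mu_V^+$.

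For a set $A$, let $E_A$ be the kernel that resamples the spins of $A\cap V$ given all the others. It acts on functions as a conditional expectation. Let $\var_A$ and $\Ent_A$ be the corresponding conditional variance and entropy, where $\Ent_\pi F=\pi[F\log F]-\pi[F]\log\pi[F]$. The dynamics is $P_t=e^{t\cL}$ with $\cL=\sum_{v\in V}(E_v-I)$, and we set
\[ \cE_A(f)=\sum_{v\in A\cap V}\pi[\var_v f]\,,\qquad \cE=\cE_V\,,\qquad \trel=\sup_f\frac{\var_\pi f}{\cE(f)}\,.\]
The norm $\|\cdot\|$ is that of $L^2(\pi)$. The mixing time $\tmix(\epsilon)$ is the first $t$ with $d_\tv(t)\le\epsilon$. Cutoff means that $\tmix(\epsilon)/\tmix(1-\epsilon)\to1$ for every fixed $\epsilon\in(0,1)$.

We use freely the FKG inequality, monotonicity in boundary conditions, and the fact that $E_A$ and $P_t$ preserve increasing functions. We also use the Edwards--Sokal coupling with the FK model, in which a configuration of $\mu_D^\pm$ is obtained from the wired FK measure by giving the boundary cluster the sign $\pm$ and the other clusters independent fair signs. See~\cite{Grimmett,LP}.

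\subsubsection*{Equilibrium inputs}
We rely on four published results.
\begin{itemize}
\item[(I1)] \emph{Crossing estimates}~\cite{DHN}. In the critical FK-Ising model on a rectangle, with any boundary wiring, the probability of an open left-right crossing is bounded away from $0$ and $1$ in terms of the aspect ratio only.
\item[(I2)] \emph{One-point function} (see~\cite{CHI}). We have $c\,r^{-1/8}\le\mu^+_{\Lambda_r}[\sigma_0]\le C r^{-1/8}$.
\item[(I3)] \emph{The Ding--Song--Sun inequality}~\cite[Corollary 1.3]{DSS}. For a ferromagnetic Ising model on any finite graph with any external fields, $\Cov(\sigma_u,\sigma_v)$ is at most its value with all fields equal to zero.
\item[(I4)] \emph{Convergence of interfaces}~\cite{CDHKS,KS}. Let $\Omega_j$ be Jordan polygons made of unit squares, with a spin at the center of each square. Two marked vertices split $\partial\Omega_j$ into two arcs, carrying minus and plus boundary conditions respectively. Let $\gamma_j$ be the interface bounding the minus cluster of the minus arc. Suppose that $r_j\to\infty$ and that the sets $(\Omega_j-z_j)/r_j$ are uniformly bounded and converge in the Carath\'eodory sense with respect to $0$. Let $\varphi_j$ map $\Omega_j$ conformally onto the unit disc with $\varphi_j(z_j)=0$, and suppose that the images of the marked vertices tend to $-1$ and $1$. Then $\varphi_j(\gamma_j)$ converges in law, as a curve, to chordal $\mathrm{SLE}_3$. The limit meets the unit circle only at $\pm1$, and visits any given open subset of the disc with positive probability~\cite{RS}.
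\end{itemize}

For $k\ge1$, let $R_1=\Lambda_{4k}\cap\{y>2k\}$. Let $\cC_1$ be the event that a plus path crosses the lattice rectangle $[-\frac72k,\frac72k]\times[\frac52k,\frac72k]$ horizontally, and define $R_i,\cC_i$ for $i=2,3,4$ by rotation. Then
\begin{equation}\label{eq-rsw}
\mu^-_{R_i}(\cC_i)\ge c_0
\end{equation}
for an absolute $c_0>0$. Indeed, by (I1), with probability at least $c$ the smaller rectangle has an open crossing that is not connected to the boundary of $R_i$, and this crossing is plus with probability $\frac12$. (For bounded $k$ the claim is trivial.)

Let $\cC\supset\bigcap_i\cC_i$ be the event that the annulus $\Lambda_{4k}\setminus\Lambda_{2k}$ contains a plus circuit around $\Lambda_{2k}$. By FKG and monotonicity,
\begin{equation}\label{eq-circuit}
\pi\big(\cC\mid\mbox{the spins outside the annulus}\big)\ge c_0^4\,,
\end{equation}
and this remains true when some sites of the annulus are frozen to plus.

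To \emph{explore} $\Lambda_{4k}$, reveal all spins outside $\Lambda_{4k}\cap V$, and then repeatedly reveal the neighbors of revealed minus sites. Given what has been revealed, the remaining set $U$ carries the law $\mu_U^+$. On the event $\cC$ we have $U\supset\Lambda_{2k}\cap V$. In a standard model $U$ is a domain, since every site outside $U$ is joined to $\Z^2\setminus\Lambda_{4k}$ through sites outside $U$.

\subsection{Sweeps and factorization of entropy}
The first lemma says that separated sets are independent up to a bounded factor per box.

\begin{lemma}\label{lem-ratio}
Let $U$ be a subset of a square of side $m$, or of the torus of side $m$, and let $\varpi$ be the Ising measure on $U$ given arbitrary spins outside it. If $1\le\ell\le m$ and $S,T\subset U$ satisfy $\dist(S,T)>\ell$, then for all $\sigma$,
\[ \Big|\log\frac{\varpi(\sigma_S,\sigma_T)}{\varpi(\sigma_S)\varpi(\sigma_T)}\Big|\le C(m/\ell)^2\,.\]
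\end{lemma}
\begin{proof}
Let $p(a,b)$ be the joint law of $(\sigma_S,\sigma_T)$. It is log-supermodular, being a marginal of a log-supermodular measure. Put
\[ \Theta=\frac{p(+,+)\,p(-,-)}{p(+,-)\,p(-,+)}\,,\]
where $\pm$ denote the constant configurations. For each $a$ the function $b\mapsto p(b\mid a)/p(b\mid -)$ is increasing. The ratio of its maximum to its minimum is at most $\Theta$, because $p(a,+)/p(a,-)$ is increasing in $a$. Its mean under $p(\cdot\mid-)$ is $1$, so its values lie in $[\Theta^{-1},\Theta]$. Hence $\Theta^{-2}\le p(b\mid a)/p(b)\le\Theta^2$.

Contract $S$ to one vertex and $T$ to another. The resulting pair of spins is a two-site Ising model with some fields and with coupling $J=\frac14\log\Theta$. After we add fields at the two vertices that cancel these, their covariance is $\tanh J$. The spins outside $U$ also act as fields. So (I3) bounds $\tanh J$ by the probability that $S$ is connected to $T$ in the FK model on $U$ in which $S$ and $T$ are each wired.

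It remains to show that this connection fails with probability at least $e^{-C(m/\ell)^2}$. If $\ell<20$, close all edges. Otherwise let $k=\lfloor\ell/20\rfloor$ and cover $U$ by $O((m/\ell)^2)$ boxes $z+\Lambda_k$. A path from $S$ to $T$ visits a site at distance at least $\ell/2$ from both sets. It therefore runs from $z+\Lambda_k$ to the outside of $z+\Lambda_{2k}$ for some $z$ such that $z+\Lambda_{4k}$ misses $S\cup T$. By (I1) each such crossing is absent with probability at least $c$, and FKG completes the proof.
\end{proof}

Fix an integer $\ell\ge1$; on the torus assume $\ell\le n/200$. On each coordinate axis choose cut points with gaps between $10\ell$ and $20\ell$, and color them alternately with two colors. For each of the four ways to pick one color per axis, delete the lattice lines through the cut points of the chosen colors. Call the four remaining sets $A_1,\ldots,A_4$, and call their connected components \emph{blocks}. Two properties are immediate:
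\begin{itemize}
\item[(S1)] Each block lies in a box $y+\Lambda_{20\ell}$, and each site belongs to at most $C$ of the enlarged boxes $y+\Lambda_{80\ell}$.
\item[(S2)] For each site $v$ there is an $i$ with $v+\Lambda_{4\ell}\subset A_i$.
\end{itemize}
The \emph{sweep of $U$ at scale $\ell$} is the kernel $\cK=E_{A_1\cap U}E_{A_2\cap U}E_{A_3\cap U}E_{A_4\cap U}$.

\begin{lemma}\label{lem-sweep}
In the setting of Lemma~\ref{lem-ratio} there is $\Delta\le C(m/\ell)^2$ such that
\begin{equation}\label{eq-density}
e^{-\Delta}\le\cK(x,y)/\varpi(y)\le e^{\Delta}\qquad\mbox{for all $x,y$}\,,
\end{equation}
and, for every $F\ge0$,
\begin{equation}\label{eq-factor}
\Ent_\varpi F\le\sum_{\mathrm{blocks}\ b}\varpi\big[\Ent_{b\cap U}F\big]+\Delta\,\varpi[F]\,.
\end{equation}
\end{lemma}
\begin{proof}
Put $W_i=U\setminus A_i$, $Z_0=U$ and $Z_i=W_i\cap\cN_\ell(Z_{i-1})$. A site of $Z_4$ would be within $3\ell$ of every $W_i$, so $Z_4=\emptyset$ by (S2). The sets $Z_{i-1}\setminus Z_i$ and $W_i\setminus Z_i$ are at distance more than $\ell$. By Lemma~\ref{lem-ratio} applied to $U\setminus Z_i$, their spins are independent given $\sigma_{Z_i}$ up to a factor $e^{\pm\Delta/4}$, for a suitable $\Delta\le C(m/\ell)^2$.

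Consequently, if $\psi\ge0$ depends only on $\sigma_{Z_{i-1}}$, then $E_{A_i\cap U}\psi=\varpi[\psi\mid\sigma_{W_i}]$ is within a factor $e^{\pm\Delta/4}$ of $\varpi[\psi\mid\sigma_{Z_i}]$. Applying this four times, starting from the density of the point mass at $x$, gives~\eqref{eq-density}.

For~\eqref{eq-factor}, assume $\varpi[F]=1$. Let $h(Z)$ be the relative entropy between the marginals of $F\varpi$ and $\varpi$ on $Z$; it is increasing in $Z$. Relative entropy with respect to a product measure is superadditive. So the chain rule and the approximate independence above give
\[ h(Z_{i-1}\cup Z_i)+h(W_i)\le h(Z_{i-1}\cup W_i)+h(Z_i)+\Delta/4\,.\]
Therefore
\[ h(Z_{i-1})-h(Z_i)\le h(U)-h(W_i)+\Delta/4=\varpi[\Ent_{A_i\cap U}F]+\Delta/4\,.\]
Now sum over $i$. The blocks of $A_i$ are independent given $\sigma_{W_i}$, so tensorization of entropy yields~\eqref{eq-factor}.
\end{proof}

\subsection{Relaxation in plus domains}
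For integers $r\ge1$ define
\[ \tau(r)=\max\big\{\trel(\mu_D^+)\;:\;D\subset\Lambda_r\mbox{ is a nonempty domain}\big\}\,.\]
This is a nondecreasing function of $r$. The following two propositions are proved in~\S\ref{sec-circuits} and~\S\ref{sec-bc} respectively.

\begin{proposition}\label{prop-local}
In any standard model, for every site $x$, every $\rho\ge1$ (with $8\rho+3\le n$ on the torus) and every $f$,
\[ \pi\big[\var_{x+\Lambda_\rho}f\big]\le C\,\tau(4\rho)\,\cE_{x+\Lambda_{4\rho}}(f)\,.\]
\end{proposition}

\begin{proposition}\label{prop-lower}
For every boundary condition $\xi$ and every $1\le r\le n/200$,
\[ \trel^\xi(n)\ge c\,(n/r)^{7/4}\,\tau(r)\,.\]
\end{proposition}

We record one consequence of Proposition~\ref{prop-local}. If $\cK$ is the sweep of $V$ at scale $\ell$, then $\|f-\cK f\|\le\sum_i\|f-E_{A_i}f\|$. By conditional independence, $\|f-E_{A_i}f\|^2$ is at most the sum of $\pi[\var_bf]$ over the blocks $b$ of $A_i$. With (S1) this gives, in any standard model,
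\begin{equation}\label{eq-sweep-energy}
\|f-\cK f\|^2\le C_1\,\tau(80\ell)\,\cE(f)
\end{equation}
for an absolute constant $C_1\ge1$.

\section{Mixing from a worst starting state}\label{sec-mixing}
This section proves Theorem~\ref{thm-main} modulo Propositions~\ref{prop-local} and~\ref{prop-lower}. Bounded values of $n$ or $r$ can always be absorbed into the constants.

\subsection{Comparison of scales}

\begin{claim}\label{clm-doubling}
We have $\tau(2r)\le C\tau(r)$ and $\trel^{\mathrm{per}}(n)\le C\tau(n)$.
\end{claim}
\begin{proof}
For a domain $V\subset\Lambda_{2r}$ take $\ell=\lfloor r/80\rfloor$, and for the torus take $\ell=\lfloor n/200\rfloor$. By~\eqref{eq-density}, $\cK(x,\cdot)\ge c\,\pi$ for every $x$. Since $\cK$ preserves $\pi$, it follows that $\|\cK f\|\le(1-c)\|f\|$ when $\pi[f]=0$. Thus $c\|f\|\le\|f-\cK f\|$, and~\eqref{eq-sweep-energy} applies.
\end{proof}

By the first assertion, Proposition~\ref{prop-lower} extends to all $r\le n$:
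\begin{equation}\label{eq-all-scales}
\tau(r)\le C(r/n)^{7/4}\,\trel^\xi(n)\qquad\mbox{for every $\xi$ and $1\le r\le n$}\,.
\end{equation}
Since $\trel^+(n)\le\tau(n)$, we get in particular
\begin{equation}\label{eq-growth}
\tau(r)\le C(r/R)^{7/4}\,\tau(R)\qquad\mbox{for }1\le r\le R\,.
\end{equation}

\subsection{Defective log-Sobolev inequalities}
For the rest of this section $(V,\pi)$ is one of the models in Theorem~\ref{thm-main}; minus boundary conditions reduce to plus by symmetry. We use Rothaus's inequality~\cite{Rothaus}: for any probability measure $\nu$ and any constant $a$,
\begin{equation}\label{eq-rothaus}
\Ent_\nu\big((f+a)^2\big)\le\Ent_\nu\big((f-\nu[f])^2\big)+2\var_\nu f\,.
\end{equation}

\begin{lemma}\label{lem-super}
For all $0<\epsilon\le1$ and all $f$,
\begin{equation}\label{eq-super}
\Ent_\pi(f^2)\le\epsilon\,\trel\,\cE(f)+C\epsilon^{-8/7}\,\pi[f^2]\,.
\end{equation}
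\end{lemma}
\begin{proof}
Let $\cH_A(f)=\sup_{a\in\R}\Ent_A((f+a)^2)$, where the supremum is taken separately for each configuration outside $A$. Let $\alpha(\rho)$ be the least constant such that
\[ \pi[\cH_A(f)]\le\alpha(\rho)\,\cE_{x+\Lambda_{4\rho}}(f)\qquad\mbox{for all $f$, all $x$ and all $A\subset V\cap(x+\Lambda_\rho)$}\,.\]
Fix an integer $Q\ge2$, put $\rho_j=20Q^j$, and consider those $j\ge0$ with $Q^j\le n/200$. For $j=0$ the set $A$ has bounded size and all single-site conditional probabilities are bounded below, so $\alpha(\rho_0)\le C$.

Let $j\ge1$, $A\subset V\cap(x+\Lambda_{\rho_j})$ and $\tilde f=f-E_Af$. Condition on the spins outside $A$. Apply~\eqref{eq-rothaus}, and then apply~\eqref{eq-factor} to $\tilde f^2$ with $U=A$ and $\ell=Q^{j-1}$. Since $E_Af$ does not depend on the spins in $A$, we have $\Ent_{b\cap A}(\tilde f^2)\le\cH_{b\cap A}(f)$. Hence
\[ \pi[\cH_A(f)]\le\sum_b\pi[\cH_{b\cap A}(f)]+CQ^2\,\pi[\var_Af]\,.\]
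The enlarged boxes of the blocks that meet $A$ lie in $x+\Lambda_{4\rho_j}$, and $\pi[\var_Af]\le\pi[\var_{x+\Lambda_{\rho_j}}f]$. So (S1) and Proposition~\ref{prop-local} give
\[ \alpha(\rho_j)\le C_2\,\alpha(\rho_{j-1})+CQ^2\,\tau(4\rho_j)\,,\]
where $C_2\ge1$ does not depend on $Q$. Choose $Q=\lceil2C_2\rceil$. By~\eqref{eq-growth},
\[ \alpha(\rho_j)\le C\sum_{i\le j}C_2^{\,j-i}\tau(4\rho_i)\le C\tau(4\rho_j)\,.\]

Now apply~\eqref{eq-factor} with $U=V$ and $\ell=Q^j$. Using (S1) and~\eqref{eq-all-scales},
\[ \Ent_\pi(f^2)\le C_3\,(\ell/n)^{7/4}\,\trel\,\cE(f)+C(n/\ell)^2\,\pi[f^2]\,.\]
Given $\epsilon$, take the largest $\ell=Q^j\le n/200$ with $C_3(\ell/n)^{7/4}\le\epsilon$. Then $(n/\ell)^2\le C\epsilon^{-8/7}$, as required. If there is no such $\ell$, then $n^2\le C\epsilon^{-8/7}$, and~\eqref{eq-super} follows from the trivial bound $\Ent_\pi(f^2)\le\log(1/\min\pi)\,\pi[f^2]$.
\end{proof}

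\subsection{Proof of Theorem~\ref{thm-main}}
The log-Sobolev inequality follows from~\eqref{eq-rothaus}, from~\eqref{eq-super} with $\epsilon=1$ applied to $f-\pi[f]$, and from the definition of $\trel$.

Next fix $0<t\le\trel$ and $f>0$. For $0\le s<t$ let $u=P_sf$ and $p=p(s)=2(1-s/t)^{-2}$. Gross's computation, together with the bound $-\pi[u^{p-1}\cL u]\ge\frac2p\,\cE(u^{p/2})$ for $p\ge2$ (see~\cite{DSC}), gives
\[ \frac{d}{ds}\log\|u\|_p\le\frac1{\pi[u^p]}\Big(\frac{p'}{p^2}\Ent_\pi(u^p)-\frac2p\,\cE(u^{p/2})\Big)\,.\]
Here $2p/p'=t-s$ and $p'/p^2=(t-s)/t^2$. Apply~\eqref{eq-super} to $u^{p/2}$ with $\epsilon=(t-s)/\trel$. The Dirichlet forms cancel, and integration yields
\[ \log\frac{\|P_tf\|_\infty}{\|f\|_2}\le C\int_0^t\frac{t-s}{t^2}\Big(\frac{\trel}{t-s}\Big)^{8/7}ds\le C\,(\trel/t)^{8/7}\,.\]
By reversibility $\|P_t\|_{1\to2}=\|P_t\|_{2\to\infty}$, so $\|P_{2t}\|_{1\to\infty}\le\|P_t\|_{2\to\infty}^2$. This proves~\eqref{eq-ultra}.

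For $t\ge2\trel$, write $P_t-\pi=P_{\trel}(P_{t-2\trel}-\pi)P_{\trel}$. The middle factor has $L^2$ norm $e^{2-t/\trel}$, whence
\[ \max_{x,y}\Big|\frac{P_t(x,y)}{\pi(y)}-1\Big|\le Ce^{-t/\trel}\,.\]
This gives the upper bound in~\eqref{eq-main}, which is trivial for $t<2\trel$. For the lower bound, let $f$ be an eigenfunction for the gap and let $x$ maximize $|f|$. Then $e^{-t/\trel}|f(x)|=|P_tf(x)-\pi[f]|\le2|f(x)|\,d_\tv(t)$.

Finally, for $\epsilon<\frac12$ the two bounds give $\tmix(\epsilon)/\tmix(1-\epsilon)\ge\log(\frac1{2\epsilon})/\log(2C)$. For a small fixed $\epsilon$ this exceeds $2$ for every $n$, which rules out cutoff.
\qed

\begin{remark}\label{rem-rates}
Suppose the heat-bath rates are replaced by other reversible single-site rates that are bounded above and below. Then $\cE$ and $\trel$ change by bounded factors, so~\eqref{eq-super} and the proof above remain valid, with constants depending on these bounds.
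\end{remark}

\section{Analysis of plus circuits}\label{sec-circuits}
We now prove Proposition~\ref{prop-local}. Place $x$ at the origin and write
\[ B=\Lambda_\rho\,,\qquad N=\Lambda_{4\rho}\setminus\Lambda_{2\rho}\,,\qquad\tau=\tau(4\rho)\,.\]
Let $R_i$, $\cC_i$ and $\cC$ be as in~\eqref{eq-rsw} and~\eqref{eq-circuit} with $k=\rho$.

\subsection{Waiting for a circuit}

\begin{lemma}\label{lem-wait}
For every function $g$ we have $\pi[g^2]\le C\,\pi[g^2\one_\cC]+C\tau\,\cE_N(g)$.
\end{lemma}
\begin{proof}
Condition on the spins outside $N\cap V$. Let $X_t$ be the dynamics that updates only $N\cap V$, and let $P^N_t$ be its semigroup. Let $X^i_t$ be the dynamics for $\mu^-_{R_i}$. By spin-flip symmetry its relaxation time is at most $\tau$.

Couple the five chains as follows. Each site has a plus clock and a minus clock, both of rate one, and each ring carries a uniform label in $[0,1]$. When the $\pm$ clock rings, the spin is set to $\pm$ if the label is at most the conditional probability of $\pm$ in that chain, and is otherwise left alone. If the $X^i$ start from all-minus, then $X_t\ge X^i_t$ on $R_i$ at all times, the sites outside $V$ being plus. Each $X^i_t$ is increasing in the set of plus rings and decreasing in the set of minus rings. By the Harris inequality for Poisson processes, the four events $\{X^i_t\in\cC_i\}$ are therefore positively correlated, from any initial states.

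Let $s=C_4\tau$. Call a state $y$ of $X^i$ \emph{bad} if $\P_y(X^i_s\in\cC_i)<c_0/2$. By~\eqref{eq-rsw} and Chebyshev's inequality, the bad states have stationary measure at most $4c_0^{-2}e^{-2C_4}$. The time-$s$ kernel of $X^i$, restricted to bad states, thus has $L^2$ norm at most $4c_0^{-2}e^{-2C_4}+e^{-C_4}$. Choose the absolute constant $C_4$ so that this is at most $2^{-16}$. Then $X^i$ is bad at $m$ prescribed multiples of $s$ with probability at most $C_\rho2^{-16m}$, where $C_\rho$ does not depend on $m$.

Consider the times $0,s,\ldots,(j-1)s$. By a union bound, the probability that some $X^i$ is bad at more than $j/8$ of them is at most $4C_\rho2^{-j}$. Otherwise, at $j/2$ or more of these times none of the four chains is bad. From each such time, $X$ is in $\cC$ after a further time $s$ with conditional probability at least $(c_0/2)^4$. Hence, from any initial state,
\[ \P\big(X_0,X_s,\ldots,X_{js}\notin\cC\big)\le4C_\rho2^{-j}+\big(1-(c_0/2)^4\big)^{j/2}\,.\]
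The operator $\one_{\cC^c}P^N_s\one_{\cC^c}$ is self-adjoint and has nonnegative entries. Letting $j\to\infty$, we conclude that its norm is at most $1-c$.

Write $g_1=g\one_\cC$ and $g_2=g-g_1$. Since $0\le I-P_s^N\le I$,
\[ c\,\|g_2\|^2\le\langle g_2,(I-P^N_s)g_2\rangle\le2\langle g,(I-P^N_s)g\rangle+2\|g_1\|^2\,.\]
By the spectral theorem, $\langle g,(I-P^N_s)g\rangle$ is at most $s$ times the Dirichlet form of $g$ for the chain $X$. Averaging over the conditioning proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-local}}
Apply Lemma~\ref{lem-wait} to $g=f-E_Bf$, for which $\pi[g^2]=\pi[\var_Bf]$. No site of $N$ is adjacent to $B$, so $E_v$ commutes with $E_B$ for $v\in N$. Hence $\cE_N(g)\le\cE_N(f)$.

Next explore $\Lambda_{4\rho}$, and let $U$ be the unrevealed domain. On $\cC$ we have $U\supset B\cap V$. Whenever $U\supset B\cap V$,
\[ \mu_U^+[g^2]=\mu_U^+[\var_Bf]\le\var_{\mu_U^+}f\le\tau\sum_{v\in U}\mu_U^+[\var_vf]\,,\]
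where the revealed spins are held fixed in $f$ and $g$. Averaging over the exploration gives $\pi[g^2\one_\cC]\le\tau\,\cE_{\Lambda_{4\rho}}(f)$.
\qed

\section{The effect of boundary conditions on relaxation}\label{sec-bc}
This section proves Proposition~\ref{prop-lower} and Theorem~\ref{thm-bc}. The proof of the proposition uses~\eqref{eq-sweep-energy}, but nothing from~\S\ref{sec-mixing}.

\subsection{Long minus paths avoid a plus boundary}
The point of the next lemma is its uniformity over all domains, however irregular. The counting in its first step is in the spirit of Birman and Series~\cite{BS}.

\begin{lemma}\label{lem-avoid}
For all $\lambda,\epsilon\in(0,1)$ there are $\delta=\delta(\lambda,\epsilon)>0$ and $r_0$ with the following property. For every $r\ge r_0$ and every domain $D\subset\Lambda_r$,
\[ \mu_D^+\big(\mbox{some minus path of diameter at least $\lambda r$ comes within $\delta r$ of $D^c$}\big)\le\epsilon\,.\]
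\end{lemma}
\begin{proof}
Call a minus path \emph{long} if its diameter is at least $\lambda r$, and call $\dist(v,D^c)$ the \emph{depth} of a site $v$.

\smallskip
\emph{Step 1: there is $\delta'>0$ such that, with probability at least $1-\epsilon/2$, every long path contains a site of depth at least $\delta'r$.}
Let $b=\lfloor\lambda r/3\rfloor$. A long path crosses one of the strips $R=[a,a+b]\times[-2r,2r]$ with $a\in b\Z$ from left to right, or does the same for a rotated strip. There are $O(1/\lambda)$ relevant strips, so it suffices to treat one of them. Let $\gamma$ denote a self-avoiding minus crossing of $R$, viewed as a curve that meets $\partial R$ only at its endpoints.

Let $W\subset\R^2$ consist of $D^c$ and the lattice edges between its sites. This set is connected and unbounded, and it is disjoint from $\gamma$. For a small $\eta>0$ put $w=\lfloor\eta r\rfloor$ and $\Pi=w\Z^2\cap R$. For each $z\in\Pi$ fix a point $q(z)\in W$ nearest to $z$ in the Euclidean metric, and let
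\[ W'=W\cup\bigcup_{z\in\Pi}[z,q(z)]\,.\]

Suppose first that $\gamma$ misses $W'$. Label each $z\in\Pi$ according to whether it lies above or below $\gamma$ in $R$. Each $z$ is joined within $W'\cap R$ to a fixed point of $\partial R$, and that point has the same label as $z$. The labels of these $|\Pi|$ boundary points are determined by the positions of the two endpoints of $\gamma$ among them. So only $(|\Pi|+1)^2\le C\eta^{-4}$ labelings can arise.

Fix one such labeling. In every column of $\Pi$, the top point is above $\gamma$ and the bottom point is below it. So some two consecutive points of the column have different labels, and $\gamma$ passes between them. Taking every tenth column, we find $c\lambda/\eta$ disjoint translates of $\Lambda_{4w}\setminus\Lambda_{2w}$, depending only on the labeling, that $\gamma$ must cross. By~\eqref{eq-circuit}, a crossing that misses $W'$ exists with probability at most
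\[ C\eta^{-4}(1-c_0^4)^{c\lambda/\eta}\,.\]
Fix $\eta$ to make this as small as needed.

Now suppose that $\gamma$ meets some segment $[z,q(z)]$ at a point $y$, and that all sites of $\gamma$ have depth less than $\delta'r$. The point $q(z)$ is also a nearest point of $W$ to $y$, so $|y-q(z)|\le2\delta'r$. Apply~\eqref{eq-circuit} to nested annuli around $q(z)$. The probability that a minus path of diameter at least $b$ comes this close to some $q(z)$ is at most $|\Pi|\,(C\delta'/\lambda)^c$. Choosing $\delta'$ small completes Step~1.

\smallskip
\emph{Step 2: deep sites are not connected to the boundary layer.}
Put $k=\lfloor\delta'r/10\rfloor$. The sites of depth at least $\delta'r$ are covered by $O(\delta'^{-2})$ boxes $z+\Lambda_k$ with $z+\Lambda_{8k}\subset D$. It suffices to show that, uniformly in $D$ and $z$, the probability of a minus path from $z+\Lambda_k$ to a site of depth at most $\delta r$ tends to $0$ as $r\to\infty$ and $\delta\to0$.

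Suppose instead that it stays above some $\epsilon'>0$ along a sequence $(D_j,z_j,r_j,\delta_j)$. Let $\Omega_j$ be the interior of the union of the unit squares centered at the sites of the component of $z_j$ in $D_j$. This component and its complement are both connected, so $\Omega_j$ is a Jordan polygon. The sets $(\Omega_j-z_j)/r_j$ are uniformly bounded and contain a fixed disc about $0$, so along a subsequence they converge in the Carath\'eodory sense. Let $\varphi_j$ map $\Omega_j$ conformally onto the unit disc with $\varphi_j(z_j)=0$. By the Koebe distortion theorem, $\varphi_j(z_j+[-k/2,k/2]^2)$ contains a fixed disc about $0$, and $|\varphi_j|\ge1-o(1)$ on sites of depth at most $\delta_jr_j$. After rotating $\varphi_j$, the following decreasing event has probability at least $\epsilon'/4$: a minus path joins $z_j+\Lambda_k$ to a site $v$ with
\[ |\varphi_j(v)|\ge1-o(1)\qquad\mbox{and}\qquad\arg\varphi_j(v)\in[\tfrac\pi4,\tfrac{3\pi}4]\,.\]

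Mark two vertices of $\partial\Omega_j$ whose images tend to $-1$ and $1$. This is possible because the harmonic measure of a single edge tends to zero. Change the boundary condition to minus along the lower arc, which can only make the above event more likely. Two more decreasing events now have probability bounded below. By~\eqref{eq-circuit} and symmetry, there is a minus circuit in $z_j+(\Lambda_{4k}\setminus\Lambda_{2k})$. By (I4), the minus cluster of the lower arc reaches $z_j+\Lambda_k$. By FKG, all three events occur together with probability bounded below.

When they do, $v$ belongs to the minus cluster of the lower arc. The interface then separates $v$ from the upper arc, so its image meets the radial segment from $\varphi_j(v)$ to the unit circle. Thus the image of the interface comes within $o(1)$ of the top quarter of the circle. This contradicts (I4).
\end{proof}

\subsection{One-sided bounds on block updates}\label{sec-onesided}
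For a measure $\nu$ and a set $Z$, let $\nu\vee Z$ be the law of a sample from $\nu$ in which all spins in $Z$ are then reset to plus. Write $\nu_1\preceq_\epsilon\nu_2$ if $\nu_1[F]\le\nu_2[F]+\epsilon$ for every increasing $F$ with values in $[0,1]$. Applying a kernel $E_A$ to both sides preserves this relation, and the errors add under composition.

\begin{lemma}\label{lem-onesided}
Let $A\subset V\subset\Z^2$ be finite, and let $\nu$ have an increasing density with respect to $\mu_V^+$. Then for all $Z\subset\Z^2$ and $s\ge2$,
\[ (\nu\vee Z)\,E_A\;\preceq_\epsilon\;\nu\vee\cN_s(Z\setminus A)\,.\]
Here $\epsilon$ is the $\nu$-probability that some minus path of diameter at least $s/2$ starts in $Z\setminus A$ and has all its other sites in $A$.
\end{lemma}
\begin{proof}
Let $\sigma\sim\nu$ and reveal $\sigma$ outside $A$. As long as some unrevealed site is adjacent to a revealed minus site of $Z\cup A$, reveal it. Let $U\subset A$ be the set left unrevealed. Outside an event of probability $\epsilon$ we have $A\setminus U\subset\cN_s(Z\setminus A)$.

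Given the revealed spins, $\sigma_U$ has an increasing density with respect to the Ising measure on $U$ with boundary condition $\sigma$. By FKG it dominates that measure. Let $\sigma'$ be obtained from $\sigma$ by resetting $Z$ to plus and resampling $A$. Every outer neighbor of $U$ is either plus in $\sigma$, or lies outside $A\cup Z$, where $\sigma'=\sigma$. So, whatever the values of $\sigma'$ on $A\setminus U$, its boundary condition on $U$ lies below that of $\sigma$. We can therefore couple the two so that $\sigma'\le\sigma$ on $U$. Off the exceptional event, this gives $\sigma'\le\sigma$ everywhere outside $\cN_s(Z\setminus A)$.
\end{proof}

\subsection{Transplanting a slow mode}
Let $K=\lceil64C_1\rceil$, with $C_1$ as in~\eqref{eq-sweep-energy}. Call a scale $r\ge K$ \emph{active} if $\tau(r)\ge K\tau(\lfloor r/K\rfloor)$.

\begin{lemma}\label{lem-transplant}
There is an absolute constant $r_1\ge K$ such that, for every active $r\ge r_1$, some increasing function $g$ of the spins in $\Lambda_r$ has the following properties.
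\begin{enumerate}
\item[(a)] We have $\cE(g)\le C/\tau(r)$ for the Ising measure on any region containing $\Lambda_{r+1}$, under any boundary condition.
\item[(b)] We have $\mu^+_\Lambda[g]-\mu^-_\Lambda[g]\ge c\,(r/R)^{1/8}$ for every box $\Lambda$ with $\Lambda_{4r}\subset\Lambda\subset\Lambda_R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D\subset\Lambda_r$ attain $\tau=\tau(r)$, let $\mu=\mu_D^+$, and let $P_t$ be its dynamics. There is an increasing $f$ with
\[ \mu[f]=0\,,\qquad\mu[f^2]=1\,,\qquad P_tf=e^{-t/\tau}f\]
(cf.~\cite{Nacu}). Indeed, increasing functions span all functions, so some increasing $F$ has a nonzero component in this eigenspace. That component equals $\lim_te^{t/\tau}(P_tF-\mu[F])$, which is increasing.

\smallskip
\emph{Step 1: the slow mode is macroscopic.}
Let $\cK$ be the sweep of $D$ at scale $\ell=\lfloor r/(80K)\rfloor$. Since $r$ is active,~\eqref{eq-sweep-energy} gives $\|f-\cK f\|\le\frac18$. By~\eqref{eq-density}, $|\cK f|\le M$ for an absolute constant $M\ge1$. Put
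\[ \Phi=\cK^2f\,,\qquad T=\tau/8\,.\]
For $t\le T$ we have $\|f-P_tf\|\le\frac18$. So $F=\cK P_t\Phi$ satisfies $\|f-F\|\le\frac12$. It is increasing, bounded by $M$, and has mean zero. Therefore $\frac14\le\mu[F^2]\le M\mu[|F|]\le2M\max F$. Writing $\delta_+$ for the point mass at the all-plus state, we obtain
\begin{equation}\label{eq-top}
(\delta_+\cK)[P_t\Phi]\ge\frac1{8M}\qquad\mbox{for all }t\le T\,.
\end{equation}

\emph{Step 2: thickening the boundary.}
Let $\epsilon=1/(160M^2)$ and $\lambda_4=1/(160K)$, so that $\lambda_4r\le\ell$ for large $r$. Working downward, choose absolute constants $\lambda_4\ge\lambda_3\ge\cdots\ge\lambda_0\ge\kappa>0$ such that
\[ \kappa+\lambda_0+\cdots+\lambda_{i-1}\le\delta(\lambda_i/2,\epsilon)\qquad(0\le i\le4)\,,\]
with $\delta(\cdot,\cdot)$ from Lemma~\ref{lem-avoid}. Let $D'=\{v\in D:\dist(v,D^c)>\kappa r\}$. We claim that
\begin{equation}\label{eq-thick}
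\mu^+_{D'}[\Phi]\le\frac1{16M}\,.
\end{equation}
To see this, define
\[ Z_0=D\cap\cN_{\lambda_0r}(D\setminus D')\,,\qquad Z_i=D\cap\cN_{\lambda_ir}(Z_{i-1}\setminus A_i)\quad(1\le i\le4)\,.\]
The sites of $Z_{i-1}$ have depth at most $(\kappa+\lambda_0+\cdots+\lambda_{i-1})r$, and $Z_4=\emptyset$ by (S2). Lemma~\ref{lem-onesided} with $\nu=\mu$, combined with Lemma~\ref{lem-avoid}, gives
\[ \mu_{D'}^+=\big(\mu\vee(D\setminus D')\big)E_{D'}\preceq_\epsilon\mu\vee Z_0\,,\qquad(\mu\vee Z_{i-1})\,E_{A_i\cap D}\preceq_\epsilon\mu\vee Z_i\,.\]
Thus $\mu^+_{D'}\cK\preceq_{5\epsilon}\mu$. Testing this against $\cK f$ gives $\mu^+_{D'}[\Phi]\le10M\epsilon$, which is~\eqref{eq-thick}.

\smallskip
\emph{Step 3: the function $g$ and its energy.}
Let $P'_t=e^{t\cL'}$ be the dynamics for $\mu^+_{D'}$. Regard $\Phi$ as a function of $\sigma_{D'}$ by setting all other spins to plus, and define
\[ g=\frac1T\int_0^TP'_t\Phi\,dt\,.\]
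Then $g$ is an increasing function of $\sigma_{D'}$ with $|g|\le M$, and $\cL'g=(P'_T\Phi-\Phi)/T\le2M/T$.

Let $\pi$ be an Ising measure as in (a), with generator $\cL$. An update of a site in $D'$ is at most as likely to produce a plus under $\cL$ as under $\cL'$. Updates elsewhere do not affect $g$. Hence $\cL g\le\cL'g$ pointwise. Since $\pi[\cL g]=0$ and $0\le M-g\le2M$,
\[ \cE(g)=\pi\big[(M-g)\,\cL g\big]\le4M^2/T\,,\]
which proves (a).

We record two bounds for use in (b). By monotonicity and~\eqref{eq-thick},
\begin{equation}\label{eq-low}
\mu^-_\Lambda[g]\le\mu^+_{D'}[g]=\mu^+_{D'}[\Phi]\le\frac1{16M}\,.
\end{equation}
Also, the monotone coupling gives $P'_t\Phi\ge P_t\Phi$ pointwise, so by~\eqref{eq-top},
\begin{equation}\label{eq-high}
(\delta_+\cK)[g]\ge\frac1{8M}\,.
\end{equation}

\emph{Step 4: sensitivity to a distant boundary.}
Let $\phi$ be the wired FK measure on $\Lambda$. Put $s=\kappa r/4$ and $k=\lfloor s/8\rfloor$. Consider the $2k\times k$ and $k\times2k$ rectangles in $\Lambda_{4r}$ with corners in $k\Z^2$; their number is bounded by an absolute constant. Let $\cQ$ be the event that each of them has an open crossing in the long direction which is connected to the boundary of $\Lambda$.

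Any choice of long crossings of these rectangles forms a connected set. This set contains a circuit around $\Lambda_{r+1}$, and it meets every path in $\Lambda_{r+1}$ of diameter more than $3k$. So, by (I1) and FKG, $\phi(\cQ)\ge c\,\phi(\Lambda_{r+1}\leftrightarrow\Lambda^c)$. Conditioning on the edges that do not touch $\Lambda_r$ gives
\[ \mu^+_{\Lambda_R}[\sigma_0]\le\phi(0\leftrightarrow\Lambda^c)\le\phi(\Lambda_{r+1}\leftrightarrow\Lambda^c)\,\mu^+_{\Lambda_r}[\sigma_0]\,.\]
By (I2) it follows that $\phi(\cQ)\ge c\,(r/R)^{1/8}$.

Build $\sigma^+\sim\mu^+_\Lambda$ and $\sigma^-\sim\mu^-_\Lambda$ from one FK configuration, with the same signs on all clusters other than the boundary cluster. Then $\sigma^+\ge\sigma^-$. If $\nu^\pm$ denotes the law of $\sigma^\pm$ given $\cQ$, we get
\begin{equation}\label{eq-es}
\mu^+_\Lambda[g]-\mu^-_\Lambda[g]\ge\phi(\cQ)\,\big(\nu^+[g]-\nu^-[g]\big)\,.
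\end{equation}
Given $\sigma^+$, the event $\cQ$ is an increasing event for independent percolation on the edges joining two plus sites. Hence $\nu^+$ has an increasing density with respect to $\mu^+_\Lambda$. Likewise $\nu^-$ has a decreasing density with respect to $\mu_\Lambda^-$, so $\nu^-[g]\le1/(16M)$ by FKG and~\eqref{eq-low}.

Under $\nu^+$ there is no minus path in $\Lambda_{r+1}$ of diameter at least $s/2$. Put
\[ Y_0=\Z^2\,,\qquad Y_i=\cN_s\big(Y_{i-1}\setminus(A_i\cap D)\big)\quad(1\le i\le4)\,.\]
Since $\delta_+=\nu^+\vee Y_0$, four applications of Lemma~\ref{lem-onesided} give $\delta_+\cK\preceq_0\nu^+\vee Y_4$. A site $v\in Y_4$ is within $4s=\kappa r$ of the complement of $A_i\cap D$ for each $i$. If $v$ were in $D'$, it would therefore be within $\kappa r\le\ell$ of the complement of each $A_i$, contrary to (S2). So $Y_4\cap D'=\emptyset$. As $g$ depends only on $\sigma_{D'}$, we conclude from~\eqref{eq-high} that
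\[ \nu^+[g]=(\nu^+\vee Y_4)[g]\ge(\delta_+\cK)[g]\ge\frac1{8M}\,.\]
Substituting these bounds in~\eqref{eq-es} proves (b).
\end{proof}

\subsection{Proofs of Proposition~\ref{prop-lower} and Theorem~\ref{thm-bc}}
Let $\pi$ be the Ising measure on the square of side $n\ge200$ with boundary condition $\xi$. Place the origin near its center and put $k=\lfloor n/16\rfloor$, so that the square contains $\Lambda_{4k+1}$.

Let $r\le n/200$ and let $g$ be an increasing function of the spins in $\Lambda_r$. Let $G=\sum_xg_x$ be the sum of its translates by $x\in(2r+1)\Z^2\cap\Lambda_k$. The number of terms is of order $(n/r)^2$. They depend on disjoint sets of spins, so $\cE(G)=\sum_x\cE(g_x)$.

Explore $\Lambda_{4k}$. By~\eqref{eq-circuit}, with probability at least $c_0^4$ the unrevealed set $U$ contains $\Lambda_{2k}$. In that case the conditional mean of $G$ is $\mu_U^+[G]\ge\mu^+_{\Lambda_{4k}}[G]$. Symmetrically, there is an event of probability at least $c_0^4$ given which the mean of $G$ is at most $\mu^-_{\Lambda_{4k}}[G]$. Hence
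\begin{equation}\label{eq-test}
\trel^\xi(n)\ge\frac{\var_\pi G}{\cE(G)}\ge c\,\frac{\Big(\sum_x\big(\mu^+_{\Lambda_{4k}}[g_x]-\mu^-_{\Lambda_{4k}}[g_x]\big)\Big)^2}{\sum_x\cE(g_x)}\,.
\end{equation}

First take $r=1$ and $g=\sigma_0$. By (I2) and monotonicity,~\eqref{eq-test} recovers the bound $\trel^\xi(n)\ge cn^{7/4}$ of~\cite{LS12}. Next, for an active $r\ge r_1$, take $g$ from Lemma~\ref{lem-transplant}. Since $\Lambda_{4r}\subset\Lambda_{4k}-x\subset\Lambda_n$, we get $\trel^\xi(n)\ge c\,(n/r)^{2-1/4}\,\tau(r)$. Thus there is an absolute constant $C_5$ such that
\begin{equation}\label{eq-final}
\tau(r)\le C_5\,(r/n)^{7/4}\,\trel^\xi(n)
\end{equation}
holds for every $r\le n/200$ that is active or smaller than $r_1$. For any other $r\le n/200$, induction on $r$ gives
\[ \tau(r)\le K\tau(\lfloor r/K\rfloor)\le K^{-3/4}\,C_5\,(r/n)^{7/4}\,\trel^\xi(n)\,.\]
So~\eqref{eq-final} holds for all $r\le n/200$, which is Proposition~\ref{prop-lower}.

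This completes the proof of Theorem~\ref{thm-main}, and makes~\eqref{eq-all-scales} available. Part~(2) of Theorem~\ref{thm-bc} follows from~\eqref{eq-all-scales} and $\trel^+(m)\le\tau(m)$. The lower bound in part~(1) is the case $m=n$ with periodic $\xi$. For the upper bound, Claim~\ref{clm-doubling} and~\eqref{eq-all-scales} give $\trel^{\mathrm{per}}(n)\le C\tau(n)\le C\,\trel^+(n)$.
\qed

\end{document}
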